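\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin = 1.1in]{geometry}
\newcommand{\E}{\mathsf{E}}
\newcommand{\var}{\mathsf{Var}}
\newcommand{\cov}{\mathsf{Cov}}
\newcommand{\pr}{\mathsf{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tsp}{\mathsf{T}}
\newcommand{\rN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\emin}{\lambda_{\min}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assmp}{Assumption}

\begin{document}

\title{Optimal Rates and Asymptotically Exact Likelihood Inference in
Multivariate Mixed Models with General Crossed Designs}
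\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We give a large sample theory for the exact likelihood in mixed models
with binary, count and continuous responses and any number of crossed factors.
The design may be sparse and unbalanced, with unbounded numbers of observations
per level. Suppose a subset of the data identifies the variance parameters at
their natural rates. We show that the global maximum likelihood estimator then
converges at an explicit and optimal rate, and that the likelihood is
asymptotically that of a location family. It follows that posterior intervals and
bootstrap-calibrated likelihood ratio regions have asymptotically exact coverage.
For crossed logistic models we verify the condition whenever the design contains
enough pairs of observations of a simple kind, whatever else it contains. The
theory uses no central limit theorem, and none holds in this generality: with
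three crossed random intercepts, the maximum likelihood estimator can have a
non-normal limit.
\end{abstract}

\section{Introduction}\label{sec:intro}

Crossed random effects appear whenever observations are classified in more than
one way, say by customer and product, or by subject, item and rater. With
non-normal responses the likelihood is then an integral of growing dimension, and
the data do not split into independent blocks. Jiang \cite{J13} proved the first
consistency results for maximum likelihood estimators (MLEs) in such generalized
linear mixed models (GLMMs), by comparing the likelihood with that of a subset of
independent observations. Ekvall and Jones \cite{EJ} made a general theory of this
subset argument and applied it to multivariate GLMMs with mixed-type responses.
They left open the rate of convergence and the limiting distribution.

Normal limits have since been obtained for linear mixed models with two crossed
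factors \cite{JWG,LSW}, for GLMMs with large independent clusters \cite{GML,JWB},
and, by Jiang \cite{J25}, for a GLMM with crossed random effects. The last result
rests on a second-order Laplace approximation, a tool suited to designs in which
each level is observed many times. Applications are often different. Few cells
are observed, the factors have very different numbers of levels, and some levels
occur twice while others occur thousands of times. Bellio et al.\ \cite{BGOV}, who
work with such data, list the rate of convergence among the main open questions
about these models. We know of no result that justifies a confidence interval
based on the full likelihood in such designs.

We consider the following model. The vector $U$ of random effects consists of $K$
independent blocks, called factors. The $k$th block holds $N_k$ independent
$\rN(0,\Sigma_k)$ vectors of fixed dimension, one for each level, and $\Sigma$
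denotes the covariance matrix of $U$. Given $U$, the responses $Y_1,\dots,Y_n$ are
independent with densities
\[
 k_i(y)\exp\{y\eta_i-b_i(\eta_i)\},\qquad \eta=X\beta+ZU,
\]
where $b_i(x)$ is $\log(1+e^x)$, $e^x$ or $x^2/2$. Thus each response is
Bernoulli, Poisson or normal with unit variance, and the types may be mixed. The
rows $x_i$ of $X$ and $z_i$ of $Z$ are non-stochastic, with $\ell_1$ norms at most
a constant $\kappa$. They are otherwise arbitrary and may change with $n$. The
parameter is $\theta=(\beta,\sigma_1,\dots,\sigma_K)\in\mathbb R^d$, where
$\beta\in\mathbb R^p$, $p\ge1$, and $\sigma_k$ lists the distinct entries of
$\Sigma_k$. Let $\Xi$ be the set on which every $\Sigma_k$ is positive definite.
The parameter set $\Theta\subset\Xi$ is compact and the true value $\theta^0$ is
interior to it. We write $f_\theta$ for the marginal density of $Y$ and
$\hat\theta$ for any global maximizer of $f_\theta(Y)$ over $\Theta$. Put
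\begin{equation}\label{eq:D}
 \cI=X^\tsp(I+ZZ^\tsp)^{-1}X,\qquad
 D=\diag\big(\cI^{1/2},N_1^{1/2}I,\dots,N_K^{1/2}I\big).
\end{equation}

Under an identification condition on the variance parameters, we prove two things.
First, $D(\hat\theta-\theta^0)=O_\pr(1)$, and no estimator does better in any
direction (Theorem \ref{thm:rate}). Second, the true parameter behaves
asymptotically like a draw from the normalized likelihood (Theorem
\ref{thm:limit}), which makes posterior intervals and the parametric bootstrap of
the likelihood ratio valid (Corollary \ref{cor:inference}). Theorem
\ref{thm:crossed} verifies the condition for crossed logistic models, with any
number of factors and with random slopes. Proposition \ref{prop:nonnormal} shows
that, under the same assumptions, the MLE need not be asymptotically normal. A
theory for general designs must therefore be based on something else.

A linear example suggests what that should be. If
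$Y_{ij}=\theta+U^{(1)}_i+U^{(2)}_j+E_{ij}$, then $\theta$ is a location parameter.
The law of the likelihood, recentered at the truth, does not depend on $\theta$,
and this alone gives exact intervals, whether or not anything is normal
\cite{Fisher,Pitman}. With binary responses there is no such symmetry. However, a
small change of $\theta$ flips only a small fraction of the responses, and we show
that learning which ones would flip says almost nothing about any given function
of $U$. The bound does not depend on the design, because the rate at which a
response flips is tied to the curvature that it adds to the conditional log
density of $U$.

Several of our tools are borrowed. Working with the whole likelihood ratio process
follows Ibragimov and Has'minskii \cite{IH}. The role of translation invariance in
limit experiments is due to Le Cam \cite{LY}, and its connection with the
bootstrap to Beran \cite{Beran}. Controlling a conditional variance while
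information is revealed gradually is the idea of stochastic localization
\cite{CE,Eldan}; a Poisson scheme for discrete measures appears in \cite{CW}. The
partial centering in \eqref{eq:center} is familiar from Markov chain Monte Carlo
\cite{PRS}.

Section \ref{sec:theory} contains the general theory and Section \ref{sec:appl}
applies it to crossed designs. Section \ref{sec:disc} says what remains open. The
longer proofs are in the Appendix.

\section{Rates and limits using subsets and supersets of the full data}
\label{sec:theory}

Limits are as $n\to\infty$, and $|\cdot|$ is the Euclidean norm. Probabilities and
expectations without a subscript are under $\theta^0$. The positive constants $c$
and $C$ may change from line to line and do not depend on $n$. The local likelihood
at $\theta$ is
\[
 L_n^\theta(h)=f_{\theta+D^{-1}h}(Y)/f_\theta(Y)\quad\text{if }\theta+D^{-1}h\in\Theta,
\]
and is zero otherwise. We write $L_n=L_n^{\theta^0}$, and
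$\rho(\theta)=\int(f_\theta f_{\theta^0})^{1/2}$ for the Hellinger affinity.

The first lemma is not specific to mixed models.

\begin{lem}\label{lem:sup}
Let $f_h$ be positive densities, smooth in $h$ near a unit cube
$Q\subset\mathbb R^d$. Let $Y$ have density $f_*>0$ and put
$\rho_h=\int(f_hf_*)^{1/2}$. If
$\int|\partial^\gamma f_h/f_h|^{4d}f_h\le C_0$ for all $h\in Q$ and all
multi-indices $\gamma$ of order at most $d$, then
\[
 \E\sup_{h\in Q}\{f_h(Y)/f_*(Y)\}^{1/2}\le C\int_Q\rho_h^{1/2}\dd h,
\]
where $C$ depends only on $C_0$ and $d$.
\end{lem}

\begin{proof}
Applying the fundamental theorem of calculus in each coordinate gives
\begin{equation}\label{eq:sobolev}
 \sup_Q|g|\le\sum_{\alpha\in\{0,1\}^d}\int_Q|\partial^\alpha g|.
\end{equation}
For $g=(f_h/f_*)^{1/2}$ we have $\partial^\alpha g=gP_\alpha$, where $P_\alpha$ is
a polynomial of degree at most $d$ in the ratios $\partial^\gamma f_h/f_h$. Two
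applications of the Cauchy--Schwarz inequality give
$\E|\partial^\alpha g|=\int(f_hf_*)^{1/2}|P_\alpha|\le
\rho_h^{1/2}(\int P_\alpha^4f_h)^{1/4}$.
\end{proof}

Both inputs can be bounded without computing the likelihood of $Y$. The affinity
can only increase when $Y$ is replaced by a subcollection of its components. The
moments can only increase when $Y$ is replaced by a superset that includes latent
variables. The lemma takes the place of the Lipschitz and covering assumptions in
\cite{EJ}, which would cost a logarithmic factor in the rate.

The superset has to be chosen with some care. Write $h=(h_0,h_1,\dots,h_K)$ and
$\Delta\beta=\cI^{-1/2}h_0$, and define $e=(I+ZZ^\tsp)^{-1}X\Delta\beta$ and
$w=Z^\tsp e$. Then
\begin{equation}\label{eq:center}
 X\Delta\beta=e+Zw,\qquad |e|^2+|w|^2=e^\tsp X\Delta\beta=|h_0|^2.
\end{equation}
Let $\Sigma(h)$ be the covariance matrix of $U$ under $\theta+D^{-1}h$, and let
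$\phi(\cdot\,;m,\Sigma)$ denote the $\rN(m,\Sigma)$ density. Under
$\theta+D^{-1}h$ we take $(U+w,Y)$ as the complete data. Its likelihood ratio
against $h=0$ is
\begin{equation}\label{eq:complete}
 \cL_\theta(h)=\frac{\phi(U;w,\Sigma(h))}{\phi(U;0,\Sigma)}
 \exp\sum_{i=1}^n\{e_iY_i-b_i(\eta_i+e_i)+b_i(\eta_i)\},
\end{equation}
and $f_{\theta+D^{-1}h}(Y)/f_\theta(Y)=\E_\theta\{\cL_\theta(h)\mid Y\}$.

\begin{lem}\label{lem:superset}
Let $\Theta'\subset\Xi$ be compact. The following quantities are bounded uniformly
in $n$ and $\theta\in\Theta'$:
\begin{enumerate}
\item $\E_\theta|\partial^\gamma\cL_\theta(0)|^M$, for every $\gamma$ and $M$;
\item $\E_\theta\{\cL_\theta(h)\log\cL_\theta(h)\}$, for $h$ in a bounded set and
$\theta+D^{-1}h\in\Theta'$.
\end{enumerate}
\end{lem}

By Jensen's inequality the same bounds hold for the likelihood ratio of $Y$. Point
2 gives uniform integrability, so the laws of $Y$ at parameters a bounded local
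distance apart are mutually contiguous. We now state our assumptions.

\begin{assmp}\label{A:info}
$\emin(\cI)\to\infty$ and $\min_kN_k\to\infty$.
\end{assmp}

\begin{assmp}\label{A:ident}
For every compact $\Theta'\subset\Xi$ and every $M$ there is a $C$ such that, for
all $n$ and $\theta\in\Theta'$,
\[
 \rho(\theta)\le C(1+t_\sigma)^{-M},\qquad\text{where }
 t_\sigma^2=\sum_{k}N_k|\sigma_k-\sigma_k^0|^2 .
\]
\end{assmp}

Assumption \ref{A:info} is necessary for uniformly consistent estimation. For
instance, if $\emin(\cI)$ stays bounded, the calculation behind point 2 gives two
well separated values of $\beta$ with contiguous laws. Assumption \ref{A:ident}
says that $\sigma_k$ is identified at the rate $N_k^{-1/2}$. It is enough to check
it for a subcollection, and the subcollection may depend on $\theta$.

No corresponding assumption is needed for $\beta$. The next lemma shows that the
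data always contain the information about $\beta$ that $\cI$ promises.

\begin{lem}\label{lem:affinity}
Under Assumption \ref{A:ident}, for every compact $\Theta'\subset\Xi$ and every
$M$, we have $\rho(\theta)\le C\{1+|D(\theta-\theta^0)|\}^{-M}$ on $\Theta'$.
\end{lem}

The following lemma is the key step. It does not use Assumption \ref{A:ident}, so
it holds for every design with diverging $D$.

\begin{lem}\label{lem:couple}
Suppose Assumption \ref{A:info} holds, and let $D(\theta_n-\theta^0)$ and
$D(\theta_n'-\theta^0)$ be bounded. Then $Y\sim f_{\theta_n}$ and
$Y'\sim f_{\theta_n'}$ can be constructed on one probability space so that, for
every $h$,
\[
 \E\big|L_n^{\theta_n}(h;Y)-L_n^{\theta_n'}(h;Y')\big|\to0 .
\]
\end{lem}

We can now prove the main results.

\begin{thm}\label{thm:rate}
Suppose Assumptions \ref{A:info} and \ref{A:ident} hold. For every $M$ there is a
$C$ such that, for all large $n$ and all $t\ge1$,
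\[
 \pr\{|D(\hat\theta-\theta^0)|>t\}\le Ct^{-M}.
\]
The rate is optimal in every direction: for unit vectors $v_n$, no estimator
$\tilde\theta$ has $v_n^\tsp D(\tilde\theta-\theta)\to0$ in probability under both
$\theta=\theta^0$ and $\theta=\theta^0+D^{-1}v_n$.
\end{thm}

\begin{proof}
Let $\Theta'\subset\Xi$ be a compact neighborhood of $\Theta$. For large $n$,
every unit cube that meets $D(\Theta-\theta^0)$ lies in $D(\Theta'-\theta^0)$.
Apply Lemma \ref{lem:sup} to the cubes of a unit grid, using Lemmas
\ref{lem:superset} and \ref{lem:affinity}, and sum. Together with
$\E L_n(h)^{1/2}\le\rho(\theta^0+D^{-1}h)$ this gives
\begin{equation}\label{eq:tail}
 \E\sup_{|h|>t}L_n(h)^{1/2}+\E\int_{|h|>t}(1+|h|^2)L_n(h)^{1/2}\dd h\le Ct^{-M}.
\end{equation}
Since $L_n\ge1$ at $h=D(\hat\theta-\theta^0)$, Markov's inequality gives the first
claim. The second follows from contiguity.
\end{proof}

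To describe the limit, let $\|L\|=\sup|L|+\int(1+|h|^2)|L(h)|\dd h$. We write
$L_n\rightsquigarrow L$ if $L_n$ and all its derivatives converge jointly in law,
uniformly on compact sets, and
$\lim_{t\to\infty}\limsup_n\pr(\|L_n1_{\{|h|>t\}}\|>\epsilon)=0$ for every
$\epsilon>0$. Functionals that are continuous for $\|\cdot\|$ then converge in
law. Let $T_gL=L(g+\cdot)/L(g)$ be the likelihood recentered at $g$.

\begin{thm}\label{thm:limit}
Suppose Assumptions \ref{A:info} and \ref{A:ident} hold. Every subsequence has a
further subsequence along which the following holds for some smooth random
function $L\ge0$ with $L(0)=1$ and $\|L\|<\infty$.
\begin{enumerate}
\item $L_n^{\theta_n}\rightsquigarrow L$ under $\theta_n$, for every sequence with
$D(\theta_n-\theta^0)$ bounded. The law of $L$ does not depend on the sequence
$\theta_n$.
\item For every measurable $\Psi\ge0$,
\begin{equation}\label{eq:transport}
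 \E\,\Psi(L)=\E\int\Psi(T_gL)\,\frac{L(g)}{\int L}\dd g .
\end{equation}
\end{enumerate}
\end{thm}

Identity \eqref{eq:transport} says that the likelihood seen from the true
parameter has the same law as the likelihood seen from a point drawn from the
normalized likelihood. In a location family this holds exactly.

\begin{proof}
By Lemma \ref{lem:superset},
$\E_{\theta_n}|\partial^\gamma L_n^{\theta_n}(h)|$ is bounded on compact sets of
$h$. By \eqref{eq:sobolev} and the Arzel\`a--Ascoli theorem, $L_n^{\theta_n}$ and
its derivatives are tight. Choose a subsequence along which $L_n$ converges. Lemma
\ref{lem:couple} shows that $L_n^{\theta_n}$ has the same limit. The tail
condition holds under $\theta^0$ by \eqref{eq:tail}. It holds under $\theta_n$ by
contiguity, because $L_n^{\theta_n}=T_{g_n}L_n$ with $g_n=D(\theta_n-\theta^0)$.
This proves point 1.

Now fix $g$ and take $\theta_n=\theta^0+D^{-1}g$. Then
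$\E_{\theta_n}\Psi(L_n^{\theta_n})=\E\{L_n(g)\Psi(T_gL_n)\}$. Let $\Psi$ be a
bounded continuous function of the restriction to a compact set. Uniform
integrability of $L_n(g)$ gives
\[
 \E\,\Psi(L)=\E\{L(g)\Psi(T_gL)\},
\]
and this extends to all measurable $\Psi\ge0$. Apply it with $\Psi(L)$ replaced by
$\Psi(L)L(-g)/\int L$, whose value at $T_gL$ is $\Psi(T_gL)/\int L$. Integrating
the result over $g$ gives \eqref{eq:transport}.
\end{proof}

\begin{cor}\label{cor:inference}
Suppose Assumptions \ref{A:info} and \ref{A:ident} hold. Let
$a_n\in\mathbb R^d$ be any nonzero vectors, and take any prior density on $\Theta$
that is bounded, and continuous and positive at $\theta^0$.
\begin{enumerate}
\item The posterior probability of $\{a_n^\tsp\theta\le a_n^\tsp\theta^0\}$ is
asymptotically uniform on $(0,1)$. Thus posterior quantiles of $a_n^\tsp\theta$
are asymptotically exact confidence limits.
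\item Let $R(\theta)=2\log\{f_{\hat\theta}(Y)/f_\theta(Y)\}$, with distribution
function $F_\theta$ under $\theta$. Then $F_{\hat\theta}\{R(\theta^0)\}$ is
asymptotically uniform, so $\{\theta:F_{\hat\theta}\{R(\theta)\}\le1-\alpha\}$ has
asymptotic coverage $1-\alpha$. For the hypothesis
$a_n^\tsp\theta=a_n^\tsp\theta^0$, the law of the likelihood ratio statistic is
estimated consistently, in L\'evy distance, by the parametric bootstrap from the
constrained MLE.
\item Along a subsequence as in Theorem \ref{thm:limit}, the posterior mean
$\bar\theta$ is locally asymptotically minimax in the following sense.
Under every $\theta_n$ as in that theorem, $D(\bar\theta-\theta_n)$ converges in
law to $\bar h=\int hL/\int L$, while every estimator $\tilde\theta$ satisfies
\[
 \lim_{r\to\infty}\liminf_n\sup_{|D(\theta-\theta^0)|\le r}
 \E_\theta|D(\tilde\theta-\theta)|^2\ge\E|\bar h|^2 .
\]
\item Suppose $\log L_n(h)=h^\tsp V_n-h^\tsp J_nh/2+o_\pr(1)$ for every $h$, with
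$V_n$ and the symmetric $J_n$ tight. Then $R(\theta^0)$ is asymptotically
$\chi^2_d$, and in every subsequential limit $(\hat h,J)$ of
$(D(\hat\theta-\theta^0),J_n)$ the law of $\hat h$ given $J$ is $\rN(0,J^{-1})$.
\end{enumerate}
\end{cor}

\begin{proof}
It suffices to argue along subsequences on which Theorem \ref{thm:limit} applies
and $D^{-1}a_n/|D^{-1}a_n|$ converges to some $v$. In local coordinates the prior
density is bounded and tends to a constant locally uniformly, so it can be ignored.

1. The posterior probability converges in law to
$\Psi(L)=\int_{v^\tsp h\le0}L/\int L$. If $g$ has density $L/\int L$, then
$\Psi(T_gL)$ is the continuous distribution function of $v^\tsp g$ evaluated at
$v^\tsp g$. It is therefore uniform, and \eqref{eq:transport} applies.

2. Under each $\theta_n$, $R(\theta_n)$ converges in law to $R=2\log\sup L$. We
claim that $R$ has no atoms. By \eqref{eq:transport}, $\pr(R=x)$ is the expected
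mass that $L/\int L$ gives to the level set $\{L=e^{-x/2}\sup L\}$. The gradient
and Hessian of a smooth function vanish almost everywhere on a level set. So, by
\eqref{eq:transport} again,
$\pr(R=x)\le\pr\{\nabla L(0)=0,\nabla^2L(0)=0\}$. Take $|h_0|=1$ and apply Lemma
\ref{lem:curv} with $x=X\Delta\beta$ and $a=e$. The second derivative of
$-\log L_n$ at zero in the direction $h_0$ is at least
$[w^\tsp\Sigma w+\sum_ie_i^2\E\{1/b_i''(\eta_i)\mid Y\}]^{-1}$, and the bracket
has bounded expectation. Hence the last probability is zero.

It follows that $F_\theta$ converges uniformly to the distribution function of
$R$, uniformly over bounded sets of $D(\theta-\theta^0)$. Theorem \ref{thm:rate}
allows us to substitute $\hat\theta$. For the linear hypothesis, use the
functional $2\log(\sup L/\sup_{v^\tsp h=0}L)$. The constrained MLE has $L_n\ge1$,
so it too is at a tight local distance by \eqref{eq:tail}.

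3. The convergence follows from Theorem \ref{thm:limit}. Let $V(L;B)$ be the trace
of the covariance matrix of the density proportional to $L1_B$, and let $B_r$ be
the ball of radius $r$ about zero. The supremum is at least the Bayes risk for the
uniform prior on $B_r$. By Theorem \ref{thm:limit}, that risk tends to the average
of $\E V(L;B_r-g)$ over $g\in B_r$. Writing $g=rx$ with $|x|<1$ and using Fatou's
lemma as $r\to\infty$, we get the lower bound $\E V(L;\mathbb R^d)$. This equals
$\E|\bar h|^2$ by \eqref{eq:transport}, since $\bar h(T_gL)=\bar h(L)-g$.

4. In the limit $L(h)=\exp(h^\tsp V-h^\tsp Jh/2)$, and $J$ is positive definite
because $L$ is integrable. Hence $\hat h=J^{-1}V$ and $R=\hat h^\tsp J\hat h$. The
map $T_g$ fixes $J$ and replaces $\hat h$ by $\hat h-g$, and $L/\int L$ is the
$\rN(\hat h,J^{-1})$ density. Now apply \eqref{eq:transport}.
\end{proof}

\section{Application to crossed designs}\label{sec:appl}

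The logit-normal model of \cite{EJ} is a quick first example. It has an
$N\times N$ table whose row and column effects share one variance, and we treat
these effects as one factor with $2N$ levels. The normal responses on the diagonal
are independent with variance $1+2\sigma_1$, so
$\rho(\theta)\le\exp(-cN|\sigma_1-\sigma_1^0|^2)$ whatever the means are. The
identity $v^\tsp\cI v=\min_w\{|w|^2+|Xv-Zw|^2\}$ shows that $\cI$ can only
decrease when observations are deleted. Keeping only the diagonal, we see that the
eigenvalue condition of \cite{EJ} gives $\emin(\cI)\ge cN$. Thus the MLE converges
at least at the rate $N^{-1/2}\asymp n^{-1/4}$ suggested there, and exactly at
that rate for the variance.

Purely binary data are harder, particularly when the $N_k$ are of different
orders. Independent subcollections then have only of order $\min_kN_k$ members,
which is too few.

\subsection{Logistic models with any number of crossed factors}

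Suppose each observation involves one level of each factor. Its \emph{pattern}
$\zeta=(\zeta_1,\dots,\zeta_K)$ lists the vectors that multiply the random effects
of these levels. With random intercepts there is one pattern, $(1,\dots,1)$. Fix a
finite set $\mathcal Z$ of patterns with nonzero components such that, for each
$k$, the vectors $\zeta_k$, $\zeta\in\mathcal Z$, span the space of the $k$th
random effect.

\subsubsection{Subcollection selection}

\begin{assmp}\label{A:pairs}
There are constants $\alpha\in(0,1]$, $c$ and $C$ such that
$\min_kN_k\ge(\max_kN_k)^\alpha$ and the following holds. For each $k$ and
$\zeta,\zeta'\in\mathcal Z$ there is a family of at least $cN_k$ pairs of binary
responses, with patterns $\zeta$ and $\zeta'$, such that
\begin{enumerate}
\item the two members of a pair have the same level of factor $k$ and different
levels of every other factor;
\item for every $l$, no level of factor $l$ occurs in more than $C(1+N_k/N_l)$ of
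the pairs.
\end{enumerate}
\end{assmp}

With random intercepts, the pairs exist in complete layouts. By picking two
observations at random at each level, one also finds them in tables thinned at
random until only of order $\max_kN_k$ observations remain. Most importantly,
Assumptions \ref{A:info} and \ref{A:pairs} survive the addition of any further
observations on the same levels, of any type and in any configuration.

Given a set $\mathcal P$ of factors, we will integrate out the factors in
$\mathcal P$ and condition on the others. For a pair from the family
$(k,\zeta,\zeta')$ with $k\in\mathcal P$, this gives a law
$g(\cdot\mid\mu;\sigma)$ on $\{0,1\}^2$. It is the law of two logistic responses
whose linear predictors are normal with mean $\mu\in\mathbb R^2$, with variances
$\sum_{l\in\mathcal P}\zeta_l^\tsp\Sigma_l\zeta_l$ and
$\sum_{l\in\mathcal P}\zeta_l'^\tsp\Sigma_l\zeta_l'$, and with covariance
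$\zeta_k^\tsp\Sigma_k\zeta_k'$. The next lemma says that no change of the means
can conceal a change of the variance parameters.

\begin{lem}\label{lem:pair}
Let $\sigma$ range over a compact set of positive definite values. For every
$\mathcal P$ and $\sigma$ there is a family $(k,\zeta,\zeta')$ with
$k\in\mathcal P$ such that, for all $\mu,\mu'\in\mathbb R^2$,
\[
 \sum_y|g(y\mid\mu;\sigma)-g(y\mid\mu';\sigma^0)|\ge
 c\,e^{-|\mu_1|-|\mu_2|}\max_{l\in\mathcal P}|\sigma_l-\sigma_l^0| .
\]
\end{lem}

\subsubsection{Rates and inference}

\begin{thm}\label{thm:crossed}
Assumption \ref{A:pairs} implies Assumption \ref{A:ident}. Hence, under
Assumptions \ref{A:info} and \ref{A:pairs},
\[
 \cI^{1/2}(\hat\beta-\beta^0)=O_\pr(1),\qquad
 N_k^{1/2}(\hat\sigma_k-\sigma_k^0)=O_\pr(1),\quad k=1,\dots,K,
\]
these rates are optimal, and Theorem \ref{thm:limit} and Corollary
\ref{cor:inference} apply.
\end{thm}

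The proof, given in the Appendix, uses subcollections of dependent pairs, which
share the levels of the smaller factors. Those levels are nuisance variables of
growing dimension. Paying for them by a covering argument would cost a multiple of
their number in the exponent, which is too much. The Pr\'ekopa--Leindler
inequality reduces the cost to their number times the squared change in the
variance parameters being tested.

\subsection{A design with a non-normal limit}

\begin{prop}\label{prop:nonnormal}
Consider the logistic model with three crossed random intercepts, true variances
equal to one, and a single predictor with values in $\{0,1\}$. There are designs
satisfying Assumptions \ref{A:info} and \ref{A:pairs} for which a multiple of
$\hat\beta-\beta^0$ converges in law to a nondegenerate limit that is not normal.
\end{prop}

\begin{proof}
Let $\Theta$ be a product of intervals and fix $m\ge2$. Take $R$ observations in
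each of the cells
\[
 (0,0,0),\ (1,0,0),\qquad (j,j,0),\ (j,0,j),\ (j+1,j,j),\quad j=1,\dots,m-1,
\]
and a single observation $Y_*$ in the cell $(m,0,0)$. The predictor is one in the
cell $(1,0,0)$ and zero elsewhere. For each factor, add $N$ pairs as in Assumption
\ref{A:pairs}, on new levels and with predictor zero. We let $N$, then $R$, then
$m$ tend to infinity, and take a diagonal sequence.

As $N\to\infty$, the independent pairs make the variance estimates consistent, by
Lemma \ref{lem:pair} and Wald's theorem. So we may treat the variances as known.
Let $\eta=x\beta+Z_0U$ be the vector of linear predictors of the replicated cells.
As $R\to\infty$, the likelihood ratios converge to those of $(\eta,Y_*)$ by
martingale convergence. They are strictly log-concave in $\beta$ (Lemma
\ref{lem:curv}), so the maximizers converge as well.

Each listed cell contains a new level, so $Z_0$ has full row rank. With
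$\alpha_j=U^{(1)}_j-U^{(1)}_0$ we have
\[
 \eta_{1,0,0}-\eta_{0,0,0}=\alpha_1+\beta,\qquad
 \eta_{j+1,j,j}-\eta_{j,j,0}-\eta_{j,0,j}+\eta_{0,0,0}=\alpha_{j+1}-2\alpha_j .
\]
Hence the linear predictor of $Y_*$ is
$\eta_*=\eta_{0,0,0}+\alpha_m=\ell^\tsp\eta-2^{m-1}\beta$, for a fixed vector
$\ell$ with $\ell^\tsp x=2^{m-1}$. Let
$J=x^\tsp(Z_0Z_0^\tsp)^{-1}x=\min\{|w|^2:Z_0w=x\}$. By the same recursion, every
solution has $w^{(1)}_m-w^{(1)}_0=2^{m-1}$, and the solution that vanishes at the
three levels numbered zero has $|w|^2=2\cdot4^{m-1}-1$. Thus
$\gamma=2^{m-1}J^{-1/2}$ lies in $[2^{-1/2},2^{1/2}]$. Also
$\lim_{R\to\infty}\cI\ge J$, which tends to infinity with $m$.

Let $\tilde\beta$ be the generalized least squares estimator based on $\eta$. Put
$\nu=J^{1/2}(\tilde\beta-\beta^0)$ and $\xi=\ell^\tsp(\eta-x\tilde\beta)$. These
are independent centered normal variables with variances $1$ and $3-\gamma^2$, and
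$\eta_*=\xi+\gamma\nu$. As a function of $u=J^{1/2}(\tilde\beta-\beta)$, the
likelihood is proportional to $e^{-V(u)}$, where
\[
 V(u)=u^2/2+\log\{1+e^{-(2Y_*-1)(\xi+\gamma u)}\}.
\]
The conditional density of $\nu$ given $(\xi,Y_*)$ is also proportional to
$e^{-V}$. If $\hat u$ minimizes $V$, the scaled error of the MLE is $\nu-\hat u$,
the constraint $\Theta$ being immaterial as $m\to\infty$. The law of $\nu-\hat u$
depends only on $\gamma$, and continuously so. We may assume that $\gamma$
converges.

Since $|\hat u|\le\gamma$, we have $\log\pr(|\nu-\hat u|>t)\sim-t^2/2$. A normal
law with such tails has variance one. But $V''>1$, so integration by parts gives
$1=\E\{(\nu-\hat u)V'(\nu)\}>\E(\nu-\hat u)^2$. Hence the law is not normal.
\end{proof}

In this design one binary observation affects the estimator at first order,
although the information diverges. The intervals and regions in Corollary
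\ref{cor:inference} remain valid.

\section{Discussion}\label{sec:disc}

A subset of the data shows that the likelihood is small far from the truth, and a
superset shows that it is smooth near the truth. Together they give the exact
rate. Valid inference then follows from a coupling that works for every design
with diverging $D$, with no approximation of the likelihood.

The results have limits. They concern the exact likelihood, normal random effects,
three canonical links, a compact parameter set and an interior true value.
Assumption \ref{A:ident} excludes designs in which some $\sigma_k$ can be
estimated only at a rate slower than $N_k^{-1/2}$, and for nested factors it has
to be checked separately.

Two questions remain open here. We have not shown that the limit $L$ always has a
unique maximizer. When it does, Theorem \ref{thm:limit} gives the limit law of the
MLE itself and the consistency of its bootstrap. This would follow if $L$ were
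strictly log-concave, which we expect but have not proved. We have also not
characterized the designs for which $\log L$ is quadratic, so in the setting of
\cite{J25} the normal limit found there is more explicit than ours. Point 4 of
Corollary \ref{cor:inference} shows that local quadraticity is all that has to be
checked. Proposition \ref{prop:nonnormal} suggests that the right condition limits
the influence of single observations.

\appendix
\section{Proofs}

We use two inequalities, both found in \cite{BL}.
\begin{itemize}
\item[(BL)] Under a density $e^{-V}$ with $\nabla^2V$ positive definite,
$\var(F)\le\E\{\nabla F^\tsp(\nabla^2V)^{-1}\nabla F\}$.
\item[(PL)] If nonnegative measurable functions satisfy
$\{a(x)b(y)\}^{1/2}\le r\{(x+y)/2\}$ for all $x$ and $y$, then
$(\int a\int b)^{1/2}\le\int r$.
\end{itemize}
Let $S(x)=1/(1+e^{-x})$ and $\psi(x)=\min(|x|,|x|^2)$. A convex function whose
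Hessian is at least $\omega I$ on the unit ball about $x^*$ exceeds its tangent
plane at $x^*$ by at least $\omega\psi(x-x^*)/2$. For all three response types,
$b_i''(x)\ge e^{-|x|}/4$, $|b_i^{(j)}(x)|\le Ce^{|x|}$ for each $j\ge2$, and
$\E\{|Y_i-b_i'(\eta_i)|^M\mid U\}\le Ce^{M|\eta_i|}$. Also
$\E_\theta e^{M|\eta_i|}\le C$ on compact subsets of $\Xi$, because $\eta_i$ is
normal with bounded mean and variance.

\begin{proof}[Proof of Lemma \ref{lem:superset}]
For point 1 it suffices to bound the moments of the derivatives of
$\log\cL_\theta$ at zero. Write $e=Ah_0$. By \eqref{eq:center}, the rows $A_i$ of
$A$ satisfy $\sum_i|A_i|^2\le p$. The sum over $i$ in \eqref{eq:complete} has
gradient $\sum_iA_i\{Y_i-b_i'(\eta_i)\}$. Its moments are bounded by the
Marcinkiewicz--Zygmund inequality, applied given $U$, and Minkowski's inequality.
Its higher derivatives are at most $C\sum_i|A_i|^2e^{|\eta_i|}$, which has bounded
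moments.

In the normal part, a derivative that involves $h_0$ is either a bounded constant
or a centered normal variable with bounded variance, since $|w|\le|h_0|$. A
derivative of order $j$ in $h_k$ alone is $N_k^{-j/2}$ times a sum of $N_k$
independent, identically distributed quadratic polynomials in normal vectors, and
these are centered if $j=1$. All other derivatives vanish.

The quantity in point 2 is a Kullback--Leibler divergence. The normal part
contributes at most $C(|w|^2+\sum_{k\ge1}|h_k|^2)$, and the responses contribute
at most $C\sum_ie_i^2e^{|e_i|}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:couple}]
We drop the subscript $n$, and use primes for quantities under $\theta'$.

\emph{The coupling.} Let $\Sigma_*$ be block diagonal with blocks
$\Sigma_k^0-C_0N_k^{-1/2}I$. Take $C_0$ so large that $\Sigma-\Sigma_*$ and
$\Sigma'-\Sigma_*$ are positive definite; so is $\Sigma_*$ for large $n$. Let
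$U_*$, $G$ and $G'$ be independent centered normal vectors with covariance
matrices $\Sigma_*$, $\Sigma-\Sigma_*$ and $\Sigma'-\Sigma_*$. Put $U=U_*+G$ and
$U'=U_*+G'$. Then
\[
 \delta=\eta'-\eta=X(\beta'-\beta)+Z(G'-G)
\]
is a function of $(G,G')$. The rows of $X$ and $Z$ are bounded in $\ell_1$, so
\[
 \|\delta\|_\infty\le\kappa|\beta'-\beta|
 +O_\pr\Big(\sum_kN_k^{-1/4}(\log N_k)^{1/2}\Big)=o_\pr(1).
\]
For $0\le s\le1$ define $Y_i(s)$, according to the type of the response, as
\[
 1\{E_i\le\eta_i+s\delta_i\},\qquad \Pi_i(e^{\eta_i+s\delta_i}),\qquad
 \text{or}\quad\eta_i+s\delta_i+E_i .
\]
Here $E_i$ is standard logistic in the first case and standard normal in the
third, $\Pi_i$ is a unit Poisson process, and all of these are independent. Put
$Y=Y(0)$ and $Y'=Y(1)$. Let $\mathcal G$ be generated by $G$, $G'$ and the whole
path $Y(\cdot)$.

We claim that, uniformly over functions $F=F(U,Y)$ with $|F|\le1$,
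\begin{equation}\label{eq:weak}
 \E\{\E(F\mid\mathcal G)-\E(F\mid Y)\}^2\to0 .
\end{equation}
We reveal $\mathcal G$ in two stages and add the quadratic variations of the
resulting martingale. A subscript $s$ denotes conditioning on what has been
revealed by time $s$ of the current stage.

\emph{Revealing $G$ and $G'$.} Let $\Omega=\Sigma_*^{-1}-\Sigma^{-1}$, whose
operator norm tends to zero. Jointly with $(U,Y)$, the vector $\Sigma_*^{-1}G$ has
the law of the endpoint of the process $s\Omega U+\Omega^{1/2}B_s$, $0\le s\le1$,
where $B$ is an independent Brownian motion. The endpoint is sufficient for $U$.
By the filtering equation \cite[Chapter 8]{LS}, the quadratic variation of $\E_sF$
grows at the rate $|\Omega^{1/2}\cov_s(U,F)|^2$. The conditional density of $U$ is
$\phi(\cdot\,;0,\Sigma)$ times a log-concave function, so (BL) gives
$\cov_s(U)\preceq\Sigma$. The rate is therefore at most
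$\|\Omega^{1/2}\Sigma\Omega^{1/2}\|_{\mathrm{op}}\var_s(F)=o(1)$. Revealing the
independent vector $G'$ changes nothing. Now $\delta$ is known.

\emph{Revealing the path.} The path of a normal response, or of a Poisson response
with $\delta_i\le0$, tells nothing more about $U$ than $Y_i$ does. Among the other
responses, those that can still jump at time $s$ do so, given $U$, with intensity
$|\delta_i|\lambda_i$. With $x=\eta_i+s\delta_i$, the cases are as follows.
\begin{center}
\begin{tabular}{lll}
Response & $\lambda_i$ & Likelihood factor at time $s$\\\hline
Bernoulli, $\delta_i>0$, $Y_i(s)=0$ & $S(x)$ & $1-S(x)$\\
Bernoulli, $\delta_i<0$, $Y_i(s)=1$ & $1-S(x)$ & $S(x)$\\
Poisson, $\delta_i>0$ & $e^x$ & $\exp\{Y_i(s)\eta_i-e^x\}$
\end{tabular}
\end{center}
In each case the negative logarithm of the factor has second derivative
$|\lambda_i'|$ in $\eta_i$, and $|\lambda_i'|\le\lambda_i$. A Bernoulli response
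that has already jumped contributes a logistic density, and the remaining
responses contribute their original factors. All of these are log-concave. Hence
the negative conditional log density of $U$ has Hessian at least
$\Sigma_*^{-1}+\sum_i|\lambda_i'|z_iz_i^\tsp$, where sums run over the responses
in the table. By (BL), for any constants $c_i$,
\begin{equation}\label{eq:key}
 \var_s\Big(\sum_ic_i\lambda_i\Big)\le\sum_ic_i^2\E_s|\lambda_i'|
 \le\sum_ic_i^2\E_s\lambda_i .
\end{equation}
By Bayes' rule, in the form of the filtering equation for point processes
\cite[Chapter IV]{Bremaud}, $\E_sF$ jumps by
$c_i=\cov_s(F,\lambda_i)/\E_s\lambda_i$ at the rate $|\delta_i|\E_s\lambda_i$. Its
predictable quadratic variation thus grows at a rate of at most
$\|\delta\|_\infty Q$, where
\[
 Q=\sum_ic_i^2\E_s\lambda_i=\cov_s\Big(F,\sum_ic_i\lambda_i\Big)
 \le\{\var_s(F)\,Q\}^{1/2}
\]
by \eqref{eq:key}. So $Q\le1$, and this stage contributes at most
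$\E\min(1,\|\delta\|_\infty)=o(1)$. This proves \eqref{eq:weak}. The construction
is symmetric under $s\mapsto1-s$, so \eqref{eq:weak} also holds with $(U',Y')$ in
place of $(U,Y)$ and the same $\mathcal G$.

\emph{The complete-data ratios are close.} Fix $h$. Let $\cL=\cL_\theta(h)$ be
computed from $(U,Y)$, and $\cL'=\cL_{\theta'}(h)$ from $(U',Y')$. The sum in
\eqref{eq:complete} equals $\sum_ie_i\{Y_i-b_i'(\eta_i)\}-\sum_ir_i(\eta_i)$,
where $|r_i'(x)|\le Ce_i^2e^{|x|}$. Given $(U_*,G,G')$, the differences $Y_i'-Y_i$
are independent with variances at most $|\delta_i|e^{|\eta_i|+|\delta_i|}$. Since
$\sum_ie_i^2e^{|\eta_i|}=O_\pr(1)$, the two versions of the sum differ by
$o_\pr(1)$.

Let $H_k$ be the symmetric matrix with entries $h_k$, let
$Q_k=(\Sigma_k^0)^{-1}H_k(\Sigma_k^0)^{-1}$, and let $U_{kl}$ be the effect of
level $l$ of factor $k$. The logarithm of the normal ratio in \eqref{eq:complete}
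equals
\[
 w^\tsp(\Sigma^0)^{-1}U+\sum_k\frac{1}{2N_k^{1/2}}\sum_{l}
 \big(U_{kl}^\tsp Q_kU_{kl}-\tr Q_k\Sigma_k\big)
 -\tfrac12w^\tsp(\Sigma^0)^{-1}w-\tfrac14\sum_k\tr(Q_kH_k)+o_\pr(1).
\]
The pairs $(U_{kl},U'_{kl})$ are independent, and $\E|U_{kl}-U'_{kl}|^4\to0$
uniformly. So the leading terms of the two versions differ by a centered variable
whose variance tends to zero. Altogether, $\log\cL-\log\cL'=o_\pr(1)$.

\emph{Conclusion.} For fixed $M$, let $F=\min(\cL,M)$ and $F'=\min(\cL',M)$. Then
$\E|F-F'|\to0$. Applying \eqref{eq:weak} to $F/M$ and $F'/M$ gives
$\E|\E(F\mid Y)-\E(F'\mid Y')|\to0$. By point 2 of Lemma \ref{lem:superset}, the
truncation errors tend to zero in mean as $M\to\infty$, uniformly in $n$.
\end{proof}

The remaining proofs use two auxiliary lemmas.

\begin{lem}\label{lem:curv}
Let $f(y;\mu)$ be the marginal density of $Y$ when $\eta=\mu+ZU$. For any vectors
$x$ and $a\ne0$,
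\[
 -x^\tsp\{\nabla_\mu^2\log f(y;\mu)\}x\ge
 \frac{(a^\tsp x)^2}{a^\tsp Z\Sigma Z^\tsp a+\sum_ia_i^2\,\E\{1/b_i''(\eta_i)\mid y\}} .
\]
\end{lem}

\begin{proof}
Let $B=\diag\{b_i''(\eta_i)\}$. The left side equals
$\E(x^\tsp Bx\mid y)-\var\{\sum_ix_ib_i'(\eta_i)\mid y\}$. By (BL) and Woodbury's
identity, this is at least $\E\{x^\tsp(Z\Sigma Z^\tsp+B^{-1})^{-1}x\mid y\}$. Now
use the Cauchy--Schwarz and Jensen inequalities.
\end{proof}

\begin{lem}\label{lem:PL}
Let $\theta$ lie in a compact subset of $\Xi$. Let $\xi$ consist of the random
effects of some of the factors, with density $\phi_\theta$, and let $s^2$ be the
sum of $N_l|\sigma_l-\sigma_l^0|^2$ over these factors. Let $q_\theta(y\mid\xi)$
be the conditional density of a subcollection. Suppose $\cU$ is convex and
$\xi\notin\cU$ has probability at most $\pi$ under both $\theta$ and $\theta^0$.
Suppose also that
\[
 \{q_\theta(y\mid\xi_1)\phi_{\theta^0}(\xi_1)\,
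 q_{\theta^0}(y\mid\xi_0)\phi_{\theta^0}(\xi_0)\}^{1/2}
 \le r\{y,(\xi_0+\xi_1)/2\}
\]
for all $y$ and all $\xi_0,\xi_1\in\cU$, where $\iint r\le e^{-\Lambda}$. Then
$\rho(\theta)\le e^{-\Lambda/2}+2\pi^{1/2}+e^{Cs^2-c\Lambda}$.
\end{lem}

\begin{proof}
Let $\mathcal V=\{\phi_\theta\le e^\Lambda\phi_{\theta^0}\}$. For a small fixed
$c$, the logarithm of $\E_\theta(\phi_\theta/\phi_{\theta^0})^c$ is a sum, over
the levels, of smooth functions that vanish to second order at $\sigma^0$. So it
is at most $Cs^2$, and $\pr_\theta(\xi\notin\mathcal V)\le e^{Cs^2-c\Lambda}$.

Write the two densities of the subcollection as $g_1+r_1$ and $g_0+r_0$, where
$g_1=\int_{\cU\cap\mathcal V}q_\theta\phi_\theta\dd\xi$ and
$g_0=\int_\cU q_{\theta^0}\phi_{\theta^0}\dd\xi$. Applying (PL) for each $y$ gives
$\int(g_0g_1)^{1/2}\le e^{\Lambda/2}e^{-\Lambda}$. By the Cauchy--Schwarz
inequality, the affinity is at most this plus
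$(\int r_0)^{1/2}+(\int r_1)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:affinity}]
Let $t=|\cI^{1/2}(\beta-\beta^0)|$. By Assumption \ref{A:ident} we may suppose
that $t$ is large and $t_\sigma\le t^{1/8}$. Define $e$ and $w$ as in
\eqref{eq:center} with $\Delta\beta=\beta-\beta^0$. We apply Lemma \ref{lem:PL} to
the full data, with $\xi=U$ and the convex set
\[
 \cU=\Big\{u:\sum_ie_i^2e^{2|z_i^\tsp u|}\le t^3\Big\}.
\]
Since $|e|\le t$, the inequalities of Minkowski and Markov give $\pi\le Ct^{-M}$
for every $M$.

Let $u_0,u_1\in\cU$ have midpoint $u$. Put $v=u_1-u_0$,
$\delta=X(\beta-\beta^0)+Zv$ and $\omega_i=e^{-|z_i^\tsp u|}$. Since
$b_i''(x)\ge e^{-|x|}/4$, the geometric mean in Lemma \ref{lem:PL} is at most
\[
 q_{(\theta+\theta^0)/2}(y\mid u)\,\phi_{\theta^0}(u)\,e^{-c\Gamma},\qquad
 \Gamma=|v|^2+\sum_i\omega_i\psi(\delta_i).
\]
Because $u\in\cU$, we have $\sum_ie_i^2/\omega_i\le t^3$ and
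$|e_i|/\omega_i\le t^{3/2}$. Use \eqref{eq:center}, and treat the terms with
$|\delta_i|\le1$ and $|\delta_i|>1$ separately, to get
\[
 t^2=e^\tsp\delta-w^\tsp v\le t^{3/2}(\Gamma^{1/2}+\Gamma)+t\,\Gamma^{1/2}
 \le t^{3/2}(1+2\Gamma).
\]
So we may take $\Lambda=ct^{1/2}$, while $s^2\le t^{1/4}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pair}]
Write the linear predictors as $\mu_j+s_j\varepsilon_j$, $j=1,2$, where the
$\varepsilon_j$ are standard normal with correlation $r$. Let $S_j$ and $S_j'$ be
the values of $S$ and $S'$ at these predictors. Regard $H=\E(S_1S_2)$ as a
function of the marginal probabilities $\pi_j=\E S_j$ and of $(s_1,s_2,r)$. Since
$\partial H/\partial\pi_1=\E(S_1'S_2)/\E S_1'$ lies in $[0,1]$, and likewise for
$\pi_2$, it suffices to bound from below the change in $H$ when $\pi_1$ and
$\pi_2$ are held at their values under $(\mu,\sigma)$.

With the $\pi_j$ fixed and the $s_j$ bounded, the means stay within a constant of
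$\mu$, because $\E S_j\asymp S(\mu_j)$ and $1-\E S_j\asymp1-S(\mu_j)$. Gaussian
integration by parts and implicit differentiation give
\[
 \frac{\partial H}{\partial r}=s_1s_2\E(S_1'S_2'),\qquad
 \frac{\partial H}{\partial s_1}=\E(S_1')\,\cov_*\{\varepsilon_1,m(\varepsilon_1)\}.
\]
Here $m(x)=\E(S_2\mid\varepsilon_1=x)$, so that
$m'(x)=rs_2\E(S_2'\mid\varepsilon_1=x)$, and $\cov_*$ is taken under the law of
$\varepsilon_1$ reweighted by $S_1'$. We have $S'(\mu)\asymp e^{-|\mu|}$ and
$|\log S'(\mu+x)-\log S'(\mu)|\le|x|$. Therefore, with
$\omega=e^{-|\mu_1|-|\mu_2|}$, the derivative $\partial H/\partial r$ lies between
$c\omega$ and $C\omega$, and each $\partial H/\partial s_j$ is $r$ times a
quantity between these bounds.

Let $\Delta=\max_{l\in\mathcal P}|\sigma_l-\sigma_l^0|$. For a pattern $\zeta$,
let $v_l=\zeta_l^\tsp\Sigma_l\zeta_l$ and $s^2=\sum_{l\in\mathcal P}v_l$. The
family $(k,\zeta,\zeta)$ has correlation $r_k=v_k/s^2\ge c$, and these
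correlations sum to one over $k\in\mathcal P$. Hence there is a $k$ for which
$r_k-r_k^0$ does not have the opposite sign to $s-s^0$, and
$|r_k-r_k^0|\ge K^{-1}\max_l|r_l-r_l^0|$. For this family the changes in $s$ and
$r$ move $H$ in the same direction, so $H$ changes by at least
$c\omega\max_l|v_l-v_l^0|$. This proves the lemma unless
$|v_l-v_l^0|\le\epsilon\Delta$ for all patterns and all $l\in\mathcal P$, where
$\epsilon$ is a small constant.

In that case, the spanning property gives a family with
$|\zeta_k^\tsp(\Sigma_k-\Sigma_k^0)\zeta_k'|\ge c\Delta$. Its $s_j$ change by at
most $C\epsilon\Delta$, and its $r$ by at least $(c-C\epsilon)\Delta$. So $H$
changes by at least $c\omega\Delta$ if $\epsilon$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crossed}]
Order the factors so that $N_1\le\dots\le N_K$. Fix $\theta\in\Theta'$ and write
$t=t_\sigma$. We may assume that $t$ is large. Then so is $N_1$, since
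$t\le CN_1^{1/(2\alpha)}$.

\emph{Choice of subcollection.} Let $\epsilon=\alpha/(10K)$ and
$\Delta_k=\max_{l\ge k}|\sigma_l-\sigma_l^0|$. Some $k$ has
$N_k\Delta_k^2\ge t^2/K$, so there is a smallest $k$ with
$N_k\Delta_k^2\ge t^{k\epsilon}$. For this $k$ put $\Delta=\Delta_k$,
$\lambda=t^{k\epsilon}$ and $\mathcal P=\{k,\dots,K\}$.

Take the family given by Lemma \ref{lem:pair}, and say it belongs to factor
$k'\ge k$. It has at least $cN_{k'}$ pairs. By Assumption \ref{A:pairs}, each of
them shares a level of a factor in $\mathcal P$ with at most $CN_{k'}/N_k$ others.
A greedy choice therefore gives at least $c_0N_k$ pairs, for some $c_0\le1$, no
two of which share such a level. If $k=1$ these pairs are independent with bounded
means, and Lemma \ref{lem:pair} gives
$\rho(\theta)\le e^{-cN_1\Delta^2}\le e^{-ct^\epsilon}$.

Suppose now that $k>1$. Keep $m=\lfloor c_0\lambda/\Delta^2\rfloor$ of the pairs,
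and let $\xi$ hold the effects of factors $1,\dots,k-1$. Minimality of $k$ gives
$N_l\Delta_l^2<\lambda t^{-\epsilon}$ for $l<k$. Hence, with $s$ as in Lemma
\ref{lem:PL},
\begin{equation}\label{eq:sizes}
 s^2\le K\lambda t^{-\epsilon},\quad \dim\xi\le Cmt^{-\epsilon},\quad
 m\Delta^2\asymp\lambda\le CN_1^{1/20},\quad \Delta^2\le CN_1^{-19/20}.
\end{equation}
Given $\xi$, the pairs are independent. Pair $a$ has law
$g(\cdot\mid\mu_a(\beta,\xi);\sigma)$, where $\mu_a$ is linear in $(\beta,\xi)$.
Let $\omega_a=\exp\{-\|\mu_a(0,\xi)\|_1\}$ and $\omega=\min_a\omega_a$. With
$A=200/\alpha$, define the convex set
\[
 \cU=\Big\{\xi:\sum_a\omega_a^{-A}\le mt^{\epsilon/4}\Big\}.
\]
As before, $\pi\le Ct^{-M}$ for every $M$. On $\cU$ we have
$\omega^{-1}\le CN_1^{1/100}$, since $m\le N_1^{1/\alpha}$.

\emph{A bound for one pair.} Every derivative of $S$ is at most a constant times
$\min(S,1-S)$ in absolute value. By the heat equation, derivatives of $g$ in
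$\sigma$ are combinations of derivatives in $\mu$. It follows that the second
derivatives of $\log g$ in $(\mu,\sigma)$ are bounded, uniformly in $\mu$. Given
$y$, the centered linear predictors $V$ of a pair have density at most
$Ce^{\|V\|_1}$ relative to their unconditional law. So Lemma \ref{lem:curv} gives
$-\nabla_\mu^2\log g\succeq ce^{-\|\mu\|_1}I$.

Let $\xi_0,\xi_1\in\cU$ have midpoint $\xi$, and let
$(\bar\beta,\bar\sigma)=(\theta+\theta^0)/2$. Put $\mu_a=\mu_a(\bar\beta,\xi)$ and
$\delta_a=\mu_a(\beta,\xi_1)-\mu_a(\beta^0,\xi_0)$, and evaluate $\omega_a$ at
$\xi$. The vector $(\delta_a)$ lies in a fixed subspace
$\mathcal S\subset\mathbb R^{2m}$ of dimension at most $Cmt^{-\epsilon}$. The
geometric mean in Lemma \ref{lem:PL} is at most
\[
 \phi_{\theta^0}(\xi)\prod_ag(y_a\mid\mu_a;\bar\sigma)\,
 \exp\Big\{-\sum_a\gamma_a(y_a,\delta_a)\Big\},
\]
where
\[
 \gamma_a(y,\delta)=\log g(y\mid\mu_a;\bar\sigma)
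 -\tfrac12\log g(y\mid\mu_a+\delta/2;\sigma)
 -\tfrac12\log g(y\mid\mu_a-\delta/2;\sigma^0).
\]
The function $\gamma_a(y,\cdot)$ is convex. Its Hessian is bounded, and is at
least $c\omega_aI$ for $|\delta|\le2$. Also $|\gamma_a(y,0)|\le C\Delta^2$ and
$|\nabla\gamma_a(y,0)|\le C\Delta$.

For the rest of the proof, $\E$ and $\pr$ refer to independent
$y_a\sim g(\cdot\mid\mu_a;\bar\sigma)$, with $\xi$ fixed. Let $\delta_a^*$
minimize $\E\gamma_a(y_a,\cdot)$. Put $\gamma_a^*=\gamma_a(y_a,\delta_a^*)$ and
$v_a=\nabla\gamma_a(y_a,\delta_a^*)$. Since $\Delta/\omega_a$ is small,
\[
 |\delta_a^*|+|v_a|\le C\Delta/\omega_a,\qquad
 |\gamma_a^*|\le C\Delta^2/\omega_a^2,\qquad\E v_a=0 .
\]
The mean $\E\gamma_a^*$ is an average of two Kullback--Leibler divergences, so
Pinsker's inequality and Lemma \ref{lem:pair} give
$\E\gamma_a^*\ge c\omega_a^2\Delta^2$. By convexity, for a constant $c_1>0$,
\begin{equation}\label{eq:tangent}
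 \gamma_a(y_a,\delta_a)\ge\gamma_a^*+v_a^\tsp(\delta_a-\delta_a^*)
 +c_1\omega_a\psi(\delta_a-\delta_a^*) .
\end{equation}
In particular $\gamma_a\ge-C\Delta^2\omega^{-3}$ always.

\emph{Eliminating $\delta$.} Let $\tilde v=(\omega_a^{-1/2}v_a)$,
$\tilde\delta=(\omega_a^{1/2}\delta_a)$ and
$\tilde\delta^*=(\omega_a^{1/2}\delta_a^*)$. Let $P$ be the orthogonal projection
onto the image of $\mathcal S$ under this rescaling. Since
$P\tilde\delta=\tilde\delta$,
\[
 \sum_av_a^\tsp(\delta_a-\delta_a^*)=(P\tilde v)^\tsp(\tilde\delta-\tilde\delta^*)
 -\tilde v^\tsp(I-P)\tilde\delta^* .
\]
Let $\mathcal E$ be the event that $|(P\tilde v)_a|\le c_1\omega_a^{1/2}$ for all
$a$. On $\mathcal E$, summing \eqref{eq:tangent} and minimizing over each
$\delta_a$ gives $\sum_a\gamma_a\ge\Gamma$, where
\[
 \Gamma=\sum_a\E\gamma_a^*+R-C|P\tilde v|^2,\qquad
 R=\sum_a(\gamma_a^*-\E\gamma_a^*)-\tilde v^\tsp(I-P)\tilde\delta^* .
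\]
Off $\mathcal E$ put $\Gamma=-Cm\Delta^2\omega^{-3}$. In both cases $\Gamma$
depends only on $(y,\xi)$. So in Lemma \ref{lem:PL} we may take
$r=1_\cU(\xi)\phi_{\theta^0}(\xi)\prod_ag(y_a\mid\mu_a;\bar\sigma)e^{-\Gamma}$.

\emph{Bounding $\E e^{-\Gamma}$.} We use \eqref{eq:sizes} and Hoeffding's lemma
throughout.
\begin{enumerate}
\item By Jensen's inequality and the definition of $\cU$,
$\sum_a\E\gamma_a^*\ge c\lambda t^{-\epsilon/4}$.
\item $R$ is a sum of independent centered terms whose squared ranges sum to at
most $Cm\Delta^4\omega^{-4}\le C$. Hence $\E e^{-2R}\le C$.
\item For a standard normal vector $W$, $e^{2C|P\tilde v|^2}$ is the mean over $W$
of $\exp(2C^{1/2}\tilde v^\tsp PW)$. Since
$|\tilde v_a|\le C\Delta\omega_a^{-3/2}$, taking the expectation over $y$ first
leaves at most $\exp\{C\Delta^2\sum_a\omega_a^{-3}|(PW)_a|^2\}$. This quadratic
form has operator norm at most $C\Delta^2\omega^{-3}\le1/4$, so the logarithm of
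the mean is at most twice its trace. With $P_{aa}$ the diagonal blocks of $P$,
\[
 \log\E e^{2C|P\tilde v|^2}\le C\Delta^2\sum_a\omega_a^{-3}\tr P_{aa}
 \le C\Delta^2\Big(\dim\mathcal S\sum_a\omega_a^{-6}\Big)^{1/2}
 \le C\lambda t^{-3\epsilon/8}.
\]
\item $\pr(\mathcal E^c)\le4m\exp(-c\omega^4/\Delta^2)\le\exp(-N_1^{1/2})$, while
$-\Gamma\le CN_1^{2/25}$ on $\mathcal E^c$.
\end{enumerate}
Combining these bounds by the Cauchy--Schwarz inequality gives
$\E e^{-\Gamma}\le e^{-\Lambda}$ with $\Lambda=c\lambda t^{-\epsilon/4}$, for
large $t$ and every $\xi\in\cU$. Since $\Lambda\ge ct^\epsilon$ and
$s^2\le Ct^{-3\epsilon/4}\Lambda$, Lemma \ref{lem:PL} yields
$\rho(\theta)\le Ct^{-M}$ for every $M$. This is Assumption \ref{A:ident}.
\end{proof}

\end{document}
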